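# Covering Radius and Quantization Error of Euclidean Lattices: Arthur–Merlin Protocols and Strong #P-Hardness

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we prove that approximating the covering radius of a Euclidean lattice within any fixed factor greater than $\sqrt3$ is in coAM. These approximations are therefore not NP-hard unless the polynomial hierarchy collapses, which was previously known only for an unspecified large constant factor. The result follows from a theorem on the quantization error, the mean squared distance to the lattice: approximating it within any fixed factor greater than one is in $\mathrm{AM}\cap\mathrm{coAM}$. The protocol bounds the Gaussian measure of a Voronoi cell by a convex quadratic program on a tree with random data. We also prove that computing the quantization error exactly is strongly #P-hard.

## 1. Introduction

Given a lattice $L$ of rank $n$, the covering radius problem asks for
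$$
\mu(L)=\max_{x\in\operatorname{span}L}\ \min_{z\in L}\|x-z\|.
$$
The points that have the origin as a nearest lattice point form the Voronoi cell
$$
V(L)=\{x\in\operatorname{span}L:\ 2z^{\mathsf T}x\le\|z\|^2\ \text{ for all }z\in L\},\tag{1.1}
$$
a symmetric polytope of volume $\det L$. Replacing the maximum by a mean square gives the quantization error
$$
\mathcal E(L)=\frac1{\det L}\int_{V(L)}\|x\|^2\,dx .
$$
Its normalization $\mathcal E(L)/(n(\det L)^{2/n})$ is the quantizer constant of source coding [CS99].

We consider two promise problems with approximation factor $\gamma\ge1$. Each takes a rational basis of $L$ and a rational threshold $\tau>0$ as input:
$$
\begin{aligned}
(\gamma\text{-GapCRP})\quad&\text{YES: }\mu(L)\le\tau, &&\text{NO: }\mu(L)>\gamma\tau;\\
(\gamma\text{-GapQE})\quad&\text{YES: }\mathcal E(L)\le\tau, &&\text{NO: }\mathcal E(L)>\gamma\tau.
\end{aligned}
$$

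Guruswami, Micciancio, and Regev [GMR05] showed that $2$-GapCRP is in AM. Haviv, Lyubashevsky, and Regev [HLR09] and Magazinov [Mag17] extended this to every $\gamma>\sqrt3$. Vallentin [Val26] recently proved that the exact problem is $\Pi_2^p$-complete. Membership in AM is no obstacle to NP-hardness: for linear codes, the covering radius is NP-hard to approximate within every constant factor [GMR05]. Bennett and Ly [BL26] ask for which factors the lattice problem is NP-hard.

Ruling out NP-hardness calls for proofs that the covering radius is large. Such proofs were given in [GMR05] for factors of order $\sqrt{n/\log n}$, and by Regev and Stephens-Davidowitz [RS24], following [DR16], for polylogarithmic factors. Dadush [Dad19] placed a constant-factor approximation in coNP assuming the slicing conjecture, which Klartag and Lehec [KL25] have since proved. The resulting constant is large and unspecified.

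The last two results use the ranks and determinants of the canonical filtration of $L$. These data alone cannot give a factor below $\sqrt{\pi e/2}\approx2.07$. With high probability, a random lattice of determinant one has the same data as $\mathbb Z^n$ [SW14], yet its covering radius is asymptotic to $\sqrt{n/(2\pi e)}$ [ORW22], whereas $\mu(\mathbb Z^n)=\sqrt n/2$. Here we reach every factor above $\sqrt3$ by proving lower bounds on $\mathcal E(L)$ with arbitrarily small fixed relative error.

Exact computation of $\mathcal E(L)$ was studied by Dutour Sikirić, Schürmann, and Vallentin [DSV09], who gave an algorithm and proved that counting the vertices of $V(L)$ is #P-hard. We know of no earlier NP-hardness or #P-hardness result for $\mathcal E(L)$ itself.

### 1.1. Main results

We prove three theorems. In the first two, the new assertion is membership in coAM.

**Theorem 1.1.** *For every fixed $\gamma>\sqrt3$, the problem $\gamma$-GapCRP is in $\mathrm{AM}\cap\mathrm{coAM}$.*

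**Theorem 1.2.** *For every fixed $\gamma>1$, the problem $\gamma$-GapQE is in $\mathrm{AM}\cap\mathrm{coAM}$.*

**Theorem 1.3.** *Computing $\mathcal E(L)$ is #P-hard under polynomial-time Turing reductions, even for full-rank lattices $L\subseteq\mathbb Z^n$ given by a basis with entries of magnitude $O(n)$. So is deciding whether $\mathcal E(L)\le\tau$.*

**Corollary 1.4.** *Unless the polynomial hierarchy collapses, the problems in Theorems 1.1 and 1.2 are not NP-hard under deterministic polynomial-time Turing reductions.*

Section 2 proves Theorem 1.3. Section 3 constructs a protocol that works at one length scale, and Section 4 splits an arbitrary lattice into pieces to which it applies. Section 5 completes the remaining proofs. Two auxiliary lemmas are proved in Appendices A and B.

Throughout, norms are Euclidean, logarithms are natural, and rational data are written in binary. We write $\mathcal G_T$ for the centered Gaussian measure with covariance $TI$. We use Talagrand's inequality [Tal96],
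$$
W_2(\nu,\mathcal G_T)^2\le 2T\,\mathrm{KL}(\nu\,\|\,\mathcal G_T),\tag{1.2}
$$
where $W_2$ is the quadratic Wasserstein distance and KL is relative entropy. A *protocol* is a public-coin interactive proof with a constant number of rounds. Protocols define the class AM, and parallel repetition makes their error exponentially small [BM88].

### 1.2. A shared lemma on second moments

A random vector in $\operatorname{span}L$ is *uniform modulo $L$* if its image in the torus $\operatorname{span}L/L$ is uniform. A sublattice $M$ is *primitive* if $M=L\cap\operatorname{span}M$. In that case we identify $L/M$ with the projection of $L$ onto $M^\perp$. The following facts are known; see [DR16, RS24], and [Mag17, Aut13] for part (e).

**Lemma 1.5.** *Let $L$ have rank $n$.*

(a) *If $Y$ is uniform modulo $L$, then $\mathcal E(L)=\mathbb E\operatorname{dist}(Y,L)^2\le\mathbb E\|Y\|^2$.*

(b) *Let $M\subseteq L$ be primitive. If $Y_1,Y_2$ are independent and uniform modulo $M$ and $L/M$, respectively, then $Y_1+Y_2$ is uniform modulo $L$. Consequently, $\mathcal E(L)\le\mathcal E(M)+\mathcal E(L/M)$.*

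(c) *If each $T_jL$ is a lattice and $\sum_jT_j^{\mathsf T}T_j\preceq\kappa I$, then $\sum_j\mathcal E(T_jL)\le\kappa\,\mathcal E(L)$.*

(d) $\mathcal E(L)\ge n(\det L)^{2/n}/(2\pi e)$.

(e) $\mathcal E(L)\le\mu(L)^2\le3\,\mathcal E(L)$.

*Proof.* Part (a) follows from periodicity of the distance. Part (b) holds because $V(M)\times V(L/M)$ is a fundamental domain of $L$ and the law of $Y_1$ modulo $M$ is translation invariant.

Let $X$ be uniform on $V(L)$. Each $T_j$ induces a surjective homomorphism of tori, so $T_jX$ is uniform modulo $T_jL$, and (a) gives (c). Part (d) follows because $X$ has entropy $\log\det L$ and Gaussians maximize entropy for a given second moment.

The first inequality in (e) is immediate. For the second, put $f=\operatorname{dist}(\cdot,L)^2$. The parallelogram law, applied to shortest representatives of $x$ and $x-w$, gives
$$
f(2x-w)+f(w)\le2f(x)+2f(x-w).
$$
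Averaging over the torus yields $f(w)\le3\mathcal E(L)$ for every $w$. ∎

## 2. Strong #P-hardness of the quantization error

This section proves Theorem 1.3 by a reduction from counting perfect matchings, which is #P-hard [Val79]. We vary the length of one coordinate and recover the count by interpolation.

*Proof of Theorem 1.3.* Let $G$ be a simple graph with vertex set $[p]$ and edge set $E$, where $p\ge4$ is even.

**Construction.** Index the coordinates by $\mathcal I=\{0\}\cup[p]\cup E$. For $v\in[p]$, let $c_v\in\{0,1\}^{\mathcal I}$ be the indicator of $\{0,v\}\cup\{e:e\ni v\}$, and let $\mathcal C$ be the binary code spanned by these vectors. For each integer $\alpha\in[2p,3p+2]$, set $\ell_0=\alpha$, $\ell_v=4p$, and $\ell_e=1$, and define
$$
L_\alpha=\{(\ell_iz_i)_{i\in\mathcal I}:\ z\in\mathbb Z^{\mathcal I},\ z\bmod2\in\mathcal C\}.
$$
A basis is obtained by applying $\operatorname{diag}(\ell_i)$ to the vectors $c_v$ and to twice the unit vectors indexed by $\{0\}\cup E$. Its entries are $O(p)$. Put $a=\alpha^2$ and $b=16p^2$, so that $4p\le a\le b-p$.

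**Distance identities.** Let the $y_i$ be independent and uniform on $[-1,1]$. Then $(\ell_iy_i)_i$ is uniform modulo $L_\alpha$. The distances from $y_i$ to the even and odd integers are $|y_i|$ and $1-|y_i|$. Hence
$$
\mathcal E(L_\alpha)=\frac13\sum_i\ell_i^2+\mathbb E\min_{c\in\mathcal C}\sum_{i:\,c_i=1}U_i,\tag{2.1}
$$
where the variables $U_i=\ell_i^2(1-2|y_i|)$ are independent and uniform on $[-\ell_i^2,\ell_i^2]$.

For $S\subseteq[p]$, let $\partial S$ be its edge cut, and define
$$
w(S)=\sum_{i\in S\cup\partial S}U_i,\qquad m_0=\min_{|S|\text{ even}}w(S),\qquad m_1=\min_{|S|\text{ odd}}w(S),\qquad\Delta=m_1-m_0 .
$$
The minimum in (2.1) equals $m_0+\min(0,\Delta+U_0)$.

Changing the signs of $U_i$ for $i\in T\cup\partial T$ preserves their joint law and replaces $w(S)$ by $w(S\triangle T)-w(T)$. Taking $|T|$ odd shows that $\Delta$ is symmetric. Thus $\mathbb E\min(0,\Delta+U_0)=-\frac12\mathbb E|\Delta+U_0|$. For real $x$,
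$$
\mathbb E|x+U_0|=\frac{x^2+a^2-(|x|-a)_+^2}{2a}.
$$
Consequently, $a\,\mathcal E(L_\alpha)=g(a)$, where
$$
g(a)=\kappa a+\frac{a^2}{12}-\frac14\mathbb E\Delta^2+\frac12\mathbb E(\Delta-a)_+^2
$$
and $\kappa$ does not depend on $a$. For real $a>0$, this gives
$$
g''(a)=\tfrac16+\Pr(\Delta>a).\tag{2.2}
$$

**The upper tail.** The minimizer defining $m_0$ is almost surely unique. Sign changes with $|T|$ even preserve $\Delta$ and act transitively on the $2^{p-1}$ possible minimizers. Therefore
$$
\Pr(\Delta>a)=2^{p-1}\Pr(m_0=0,\ m_1>a).
$$
Let $4p\le a\le b-p$. The event on the right occurs exactly when $w(\{v\})>a$ for every $v$. Necessity is clear. Conversely, these inequalities give $U_v>a-p$, and hence $w(S)>|S|(a-2p)\ge a$ whenever $|S|\ge2$.

Conditioning on the edge variables now yields
$$
\Pr(\Delta>a)=\frac{\phi(b-a)}{2b^p},\qquad\phi(s)=\mathbb E\prod_{v=1}^p\Bigl(s+\sum_{e\ni v}U_e\Bigr).\tag{2.3}
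$$
In the expansion of $\phi(0)$, each vertex selects an incident edge. A term has nonzero expectation exactly when every selected edge is selected by both endpoints. Since $\mathbb EU_e^2=1/3$, the number of perfect matchings is $3^{p/2}\phi(0)$.

**Interpolation.** By (2.2) and (2.3), $g$ agrees on $[4p,b-p]$ with a polynomial $\widehat g$ of degree at most $p+2$. The $p+3$ values $\mathcal E(L_\alpha)$ determine $\widehat g$, and the number of perfect matchings is
$$
2\cdot3^{p/2}\,b^p\bigl(\widehat g''(b)-\tfrac16\bigr).
$$
This integer is an affine function of those values, with rational coefficients of polynomial encoding length. Polynomially many bits of each value therefore determine it, and binary search obtains these bits from threshold queries. ∎

## 3. A protocol at one length scale

Merlin can show that a point is close to a lattice by exhibiting a lattice vector. To obtain a bound in the other direction, we use lattice vectors as inequalities in (1.1). They will certify that the Voronoi cell has small Gaussian measure. Since its volume is known, its second moment must then be large.

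For $t>0$ and $Y$ uniform modulo $L$, define
$$
\Psi_t(L)=-2t^2\log\mathbb E\exp\Bigl(-\frac{\operatorname{dist}(Y,L)^2}{2t^2}\Bigr).
$$
Then $\Psi_t(L)=t^2\Psi_1(L/t)$, and Jensen's inequality gives $\Psi_t(L)\le\mathcal E(L)$. Writing $J(K)=-2\log\mathcal G_1(K)$, we have
$$
J(V(L))=\Psi_1(L)+n\log(2\pi)-2\log\det L.\tag{3.1}
$$

### 3.1. Gaussian measure and a quadratic program on a tree

Consider the complete $B$-ary tree of depth $D$. Write $|v|$ for the depth of a node, and $v\preceq\ell$ if $v$ is a nonroot node on the path to the leaf $\ell$. For families of vectors in $\mathbb R^n$ indexed by the nonroot nodes, set
$$
\langle u,u'\rangle_*=D\sum_vB^{-|v|}u_v^{\mathsf T}u'_v .
$$
Let the increments $\xi_v$ be independent with law $\mathcal G_{1/D}$. For a nonempty polyhedron $K\subseteq\mathbb R^n$, define
$$
Z(K,\xi)=\min\Bigl\{\|u\|_*^2:\ \sum_{v\preceq\ell}(\xi_v+u_v)\in K\ \text{ for every leaf }\ell\Bigr\}.\tag{3.2}
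$$
Omitting inequalities of $K$ can only decrease this value.

Program (3.2) discretizes the stochastic control formula of Boué and Dupuis [BD98] and Borell [Bor00]. Sampled trees are a standard source of lower bounds in stochastic programming [Sha03]. We need a tree of constant depth to suffice in every dimension, as the next theorem shows.

**Theorem 3.1.** *Let $K\subseteq\mathbb R^n$ be a polytope with nonempty interior, let $B\ge D$, and put $Z=Z(K,\xi)$.*

(a) $\mathbb EZ\le J(K)$.

(b) *If $K$ contains the ball of radius $\delta\sqrt n$ about the origin and $D\ge\delta^{-2}$, then*
$$
\mathbb EZ\ge\Bigl(1-\frac DB\Bigr)J(K)-\frac{7n}{\delta\sqrt D}.
$$

(c) *If $J(K)\le Cn$, then $|Z-\mathbb EZ|\le(8\sqrt C+16)\,n/\sqrt B$ with probability at least $8/9$.*

*Proof.* We first compare $J(K)$ with the value $\Phi$ of a $D$-stage control problem. Its optimal controls are feasible for (3.2), and their averages give a nearly matching lower bound.

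**Step 1: splitting the Gaussian integral.** For $\zeta\sim\mathcal G_{1/D}$, define three order-preserving operators on nonnegative functions:
$$
\mathsf PF(x)=\mathbb EF(x+\zeta),\qquad
\mathsf QF(x)=\inf_u\Bigl(F(x+u)+\frac D2\|u\|^2\Bigr),\qquad
\mathsf HF(x)=-\log\mathbb Ee^{-F(x+\zeta)} .
$$
The Gibbs variational principle states that
$$
\mathsf HF(x)=\min_\nu\Bigl(\int F(x+y)\,d\nu(y)+\mathrm{KL}(\nu\,\|\,\mathcal G_{1/D})\Bigr).
$$
Restricting $\nu$ to translates of $\mathcal G_{1/D}$ gives $\mathsf HF\le\mathsf{QP}F$. Coupling the minimizing $\nu$ optimally with $\mathcal G_{1/D}$ and applying (1.2) gives $\mathsf{PQ}F\le\mathsf HF$, as in [BG99].

Let $F_0$ be zero on $K$ and $+\infty$ elsewhere. Put $F_k=(\mathsf{PQ})^kF_0$ and $\Phi=2F_D(0)$. Since $\mathsf QF\le F$,
$$
\mathsf H^D\mathsf QF_0\le(\mathsf{QP})^D\mathsf QF_0=\mathsf QF_D\le F_D\le\mathsf H^DF_0 .
$$
Evaluating at the origin, with $g\sim\mathcal G_1$, we obtain
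$$
-2\log\mathbb Ee^{-D\operatorname{dist}(g,K)^2/2}\le\Phi\le J(K).\tag{3.3}
$$

**Step 2: the optimal controls.** Every $F_k$ is closed and convex. Its Moreau envelope $\mathsf QF_k$ has a Lipschitz gradient, so $F_{k+1}$ may be differentiated under the expectation.

Assign the state $0$ to the root. For a node $v$ of depth $k$ with parent $v^-$, put $y_v=x_{v^-}+\xi_v$. Let $u_v^*$ attain the infimum in $\mathsf QF_{D-k}(y_v)$, and set $x_v=y_v+u_v^*$. These vectors are Lipschitz functions of $\xi$, so they have finite second moments.

Every leaf state lies in $K$, so $u^*$ is feasible for (3.2). Moreover,
$$
F_{D-k+1}(x_{v^-})=\mathbb E\Bigl[F_{D-k}(x_v)+\frac D2\|u_v^*\|^2\ \Big|\ x_{v^-}\Bigr].
$$
Telescoping along a branch gives
$$
\mathbb E\|u^*\|_*^2=\Phi,\qquad\mathbb E\|u_\ell^*\|^2\le\Phi/D\quad\text{for every leaf }\ell.\tag{3.4}
$$
Together with (3.3), this proves (a).

The optimality condition at $v$ is
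$$
-Du_v^*=\nabla\mathsf QF_{D-k}(y_v)\in\partial F_{D-k}(x_v).
$$
If $w$ is a child of $v$, then $\nabla F_{D-k}(x_v)$ is the conditional mean of $\nabla\mathsf QF_{D-k-1}(y_w)=-Du_w^*$. Thus $u^*$ is a martingale along each branch. At a leaf, the condition reads
$$
(u_\ell^*)^{\mathsf T}(x-x_\ell)\ge0\qquad(x\in K).\tag{3.5}
$$

**Step 3: a lower bound for the sampled program.** Let $\bar u_v$ be the average of $u_\ell^*$ over the leaves $\ell\succeq v$. For any feasible $u$, apply (3.5) to its leaf states and average over all leaves. This gives $\langle\bar u,u-u^*\rangle_*\ge0$. Hence
$$
\|u\|_*^2\ge2\langle\bar u,u\rangle_*-\|\bar u\|_*^2\ge2\langle\bar u,u^*\rangle_*-\|\bar u\|_*^2=\|u^*\|_*^2-\|\bar u-u^*\|_*^2 .
$$
At leaves, $\bar u_v=u_v^*$. At any other nonroot node $v$, condition on the increments along the path to $v$. Then $\bar u_v$ is the average of the $B$ independent vectors $\bar u_w$ at its children, each with mean $u_v^*$. By convexity and (3.4), $\mathbb E\|\bar u_w\|^2\le\Phi/D$, so
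$$
\mathbb E\|\bar u_v-u_v^*\|^2\le\frac{\Phi}{BD}.
$$
The weights in $\|\cdot\|_*^2$ sum to $D^2$. Therefore
$$
\mathbb EZ\ge(1-D/B)\,\Phi.\tag{3.6}
$$

**Step 4: the boundary error.** Under the hypothesis of (b), the $a$-neighborhood of $K$ lies in $(1+a/(\delta\sqrt n))K$. A change of variables gives $\mathcal G_1(\lambda K)\le\lambda^n\mathcal G_1(K)$ for $\lambda\ge1$. Thus
$$
\Pr(\operatorname{dist}(g,K)\le a)\le e^{a\sqrt n/\delta}\,\mathcal G_1(K).
$$
With $c=\sqrt n/(\delta\sqrt D)$, integration by parts yields
$$
\frac{\mathbb Ee^{-D\operatorname{dist}(g,K)^2/2}}{\mathcal G_1(K)}\le\int_0^\infty se^{-s^2/2+cs}\,ds\le1+\sqrt{2\pi}\,c\,e^{c^2/2}\le e^{c^2/2+3c}.
$$
By (3.3), $\Phi\ge J(K)-c^2-6c\ge J(K)-7n/(\delta\sqrt D)$. With (3.6), this proves (b).

**Step 5: concentration.** The quantity $\sqrt Z$ is the $\|\cdot\|_*$-distance from $\xi$ to a fixed set. It is therefore $B^{-1/2}$-Lipschitz in the standard Gaussian vector $(\sqrt D\,\xi_v)_v$. The Gaussian Poincaré inequality gives $\operatorname{Var}\sqrt Z\le1/B$.

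It follows that $|\mathbb E\sqrt Z-\sqrt{\mathbb EZ}|\le1/\sqrt B$. By Chebyshev's inequality, $|\sqrt Z-\sqrt{\mathbb EZ}|\le4/\sqrt B$ with probability at least $8/9$. Since $\mathbb EZ\le Cn$, part (c) follows. ∎

### 3.2. Application to Voronoi cells

Theorem 3.1(b) requires a large inscribed ball. We obtain one by passing to a sublattice, using a variant of the sparsification of Dadush and Kun [DK16] that is proved in Appendix A.

**Lemma 3.2.** *Let $\Lambda$ be a rational lattice, and let $\rho>0$ have rational square. There is a sublattice $\Lambda'$ of finite index with no nonzero vector of length at most $\rho$, such that every coset of $\Lambda'$ in $\Lambda$ contains a vector of length at most $32\rho$. It has a basis of encoding length polynomial in those of $\Lambda$ and $\rho^2$.*

**Theorem 3.3.** *Fix a rational $\eta\in(0,1)$. There is a protocol that takes a rational lattice $\Lambda$ of rank $n\ge1$ and a rational number $\theta$, and has the following properties. If $\Psi_1(\Lambda)\ge\theta+\eta n$, some prover is accepted with probability at least $2/3$. If $\mathcal E(\Lambda)\le\theta$, every prover is accepted with probability at most $1/3$.*

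*Proof.* Put $\delta=\sqrt\eta/256$ and $\rho=2\delta\sqrt n$, so that $(64\rho)^2=\eta n/4$. Fix an integer $C\ge-2\log\mathcal G_1([-\delta,\delta])$. Choose integers $D$ and then $B$ such that
$$
\frac7{\delta\sqrt D}\le\frac\eta{16},\qquad\frac{CD}B\le\frac\eta{16},\qquad\frac{8\sqrt C+16}{\sqrt B}\le\frac\eta{16}.\tag{3.7}
$$
The tree depends only on $\eta$. We first allow exact sampling.

**Construction.**

1. Merlin sends a basis of a sublattice $\Lambda'\subseteq\Lambda$ of finite index, which Arthur checks. Let $A=n\log(2\pi)-2\log\det\Lambda'$. Arthur computes a rational $\Gamma$ with
$$
\theta+A+\eta n/4\le\Gamma\le\theta+A+\eta n/2
$$
and rejects if $\Gamma>Cn$.
2. Arthur sends two independent uniform cosets of $\Lambda'$ in $\Lambda$, together with increments $\xi_v\in\operatorname{span}\Lambda$.
3. Merlin sends a vector of length at most $32\rho$ in each of the two cosets, and a list of vectors of $\Lambda'$.
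4. Arthur checks these vectors. Let $K'\subseteq\operatorname{span}\Lambda$ be the polyhedron given by the inequalities (1.1) for the listed vectors. Arthur accepts if $Z(K',\xi)\ge\Gamma+\eta n/4$.

Write $K=V(\Lambda')$. By (3.1), $J(K)=\Psi_1(\Lambda')+A$.

**Completeness.** Merlin takes $\Lambda'$ from Lemma 3.2, so the coset test succeeds. The cell $K$ contains the ball of radius $\rho/2=\delta\sqrt n$, and hence a centered cube of side $2\delta$. Thus $J(K)\le Cn$.

Passing to $\Lambda'$ can only increase distances, so $\Psi_1(\Lambda')\ge\Psi_1(\Lambda)$. Therefore $J(K)\ge\Gamma+\eta n/2$, and Arthur does not reject in the first step. By Theorem 3.1 and (3.7), with probability at least $8/9$,
$$
Z(K,\xi)\ge J(K)-3\eta n/16\ge\Gamma+5\eta n/16 .
$$

At the optimum of (3.2), the negative gradient lies in the cone generated by the active constraint normals. The conic Carathéodory theorem selects at most as many of them as there are variables, and these constraints alone certify optimality (see, for example, [LXX26, Appendix A.1]). Merlin lists the corresponding lattice vectors, so that $Z(K',\xi)=Z(K,\xi)$. A vector defining a facet of $K$ has length at most $2\mu(\Lambda')$, so the list has polynomial encoding length.

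**Soundness.** Suppose that $\mathcal E(\Lambda)\le\theta$, and fix a first message that Arthur does not reject. If at most half of the cosets contain a vector of length at most $32\rho$, he accepts with probability at most $1/4$.

Otherwise, every coset is a sum of two such cosets, so it has a representative of length at most $64\rho$. Choose $R$ uniformly from a system of these representatives, and choose $X$ independently and uniformly from $V(\Lambda)$. Then $X+R$ is uniform modulo $\Lambda'$ and $\mathbb EX=0$. Lemma 1.5(a) gives
$$
\Psi_1(\Lambda')\le\mathcal E(\Lambda')\le\mathcal E(\Lambda)+(64\rho)^2\le\theta+\eta n/4 .
$$
Hence $J(K)\le\Gamma\le Cn$. By Theorem 3.1(a) and (c), $Z(K,\xi)\le\Gamma+\eta n/16$ with probability at least $8/9$. Every valid list satisfies $K'\supseteq K$, so on this event Arthur rejects whatever Merlin sends.

**Polynomial implementation.** Cosets can be sampled with exponentially small statistical error using the Smith normal form. Arthur samples the Gaussians in the ambient space to polynomially many bits and applies the rational orthogonal projection onto $\operatorname{span}\Lambda$. Except with exponentially small probability, the result is exponentially close to a coupled exact sample.

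Since $\sqrt{Z(K,\xi)}$ is Lipschitz in $\xi$ and $\Gamma\le Cn$, the margins of at least $\eta n/16$ above absorb the rounding. The last test is a rational convex quadratic program, which is solvable exactly in polynomial time [KTK80]. ∎

## 4. Decomposition into length scales

Applied to $L/t$, Theorem 3.3 has additive error $\eta nt^2$. A large $t$ makes this error exceed $\mathcal E(L)$, while a small $t$ can make $\Psi_t(L)$ much smaller than $\mathcal E(L)$. We therefore use different values of $t$ for different parts of the lattice.

A lattice is *stable* if it has determinant one and all its nonzero sublattices have determinant at least one. Every lattice has a *canonical filtration* by primitive sublattices
$$
\{0\}=L_0\subset L_1\subset\dots\subset L_p=L,
$$
in which $L_i/L_{i-1}$ is $\sigma_i$ times a stable lattice and $\sigma_1<\dots<\sigma_p$; see [Gra84] and [RS24, Section 2]. The following lemma, proved in Appendix B, shows that $t$ need only exceed the largest scale by a constant factor.

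**Lemma 4.1.** *For every $\varepsilon\in(0,1)$ there is a positive integer $c$ with the following property. If the canonical factors of $M$ have ranks $k_i$ and scales $\sigma_i\le s$, then*
$$
\Psi_{cs}(M)\ge(1-\varepsilon)\,\mathcal E(M)-\varepsilon\sum_ik_i\sigma_i^2 .
$$

We also need to compare a lattice with a primitive sublattice.

**Lemma 4.2.** *If $M\subseteq\Lambda$ is primitive and $\Lambda/M$ has rank $k$ and determinant at least $a^k$, where $a>0$, then*
$$
\Psi_t(\Lambda)\ge\Psi_t(M)-kt^2\log(2\pi t^2/a^2).
$$

*Proof.* By (1.1), $V(\Lambda)\subseteq V(M)\times\operatorname{span}(\Lambda/M)$. Hence
$$
\int_{V(\Lambda)}e^{-\|x\|^2/2t^2}dx\le(2\pi t^2)^{k/2}\int_{V(M)}e^{-\|x\|^2/2t^2}dx .
$$
Divide by $\det\Lambda=\det M\cdot\det(\Lambda/M)$ and take logarithms. ∎

**Theorem 4.3.** *For every fixed $\varepsilon\in(0,1/2)$ there is a positive integer $R$ such that the following holds. For every rational lattice $L$ of rank $n$, there are at most $n$ rational matrices $T_j$ and rational numbers $t_j>0$, all of polynomial encoding length, such that the lattices $T_jL$ have ranks $n_j\ge1$ and*
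$$
\sum_jT_j^{\mathsf T}T_j\preceq(1+\varepsilon)I,\qquad
\sum_jn_jt_j^2\le R\,\mathcal E(L),\qquad
\sum_j\Psi_{t_j}(T_jL)\ge(1-2\varepsilon)\,\mathcal E(L).\tag{4.1}
$$

*Proof.* We group the canonical factors into blocks, choosing the boundaries so that the loss in Lemma 4.2 is small. Let $k_i$ be the rank of the $i$th factor and $P_i$ the orthogonal projection onto its span. Put $k(s)=\sum_{\sigma_i>s}k_i$.

**Step 1: a bound on all scales.** This step follows the lower-bound method of [DR16, Dad19]. For $s\in2^{\mathbb Z}$, let $A_s=\sum_{\sigma_i>s}(s/\sigma_i)P_i$. Then $A_sL$ is a lattice of rank $k(s)$ and determinant $s^{k(s)}$, and $\sum_sA_s^2\preceq\frac43I$. Lemma 1.5(c) and (d) give
$$
\sum_{s\in2^{\mathbb Z}}s^2k(s)\le\frac{8\pi e}3\,\mathcal E(L)\le23\,\mathcal E(L).\tag{4.2}
$$
Each interval $[\sigma_i/2,\sigma_i)$ contains a power of two, so also
$$
\sum_ik_i\sigma_i^2\le92\,\mathcal E(L).\tag{4.3}
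$$

**Step 2: choosing the blocks.** Let $c$ be the constant of Lemma 4.1 for $\varepsilon/93$, and set
$$
\beta=c^2\log(8\pi c^2/\varepsilon^2),\qquad r=\lceil23\beta/\varepsilon\rceil .
$$
By (4.2), there is a residue $h\in\{0,\dots,r-1\}$ for which the numbers $s_j=2^{h+rj}$ satisfy
$$
\beta\sum_{j\in\mathbb Z}s_j^2k(s_j)\le\varepsilon\,\mathcal E(L).\tag{4.4}
$$
From now on, sums over $j$ range over the at most $n$ indices for which $(s_{j-1},s_j]$ contains some $\sigma_i$. For these indices, define
$$
t_j=cs_j,\qquad T_j=\sum_{s_{j-1}<\sigma_i\le s_j}P_i+\sum_{\sigma_i>s_j}\omega_{ij}P_i,
$$
where $\omega_{ij}$ is the power of two in $(\varepsilon s_j/(2\sigma_i),\ \varepsilon s_j/\sigma_i]$.

**Step 3: verifying the three inequalities.** The coefficient of $P_i$ in $\sum_jT_j^2$ is at most $1+\frac43\varepsilon^2\le1+\varepsilon$, which proves the first inequality. Since $n_j=k(s_{j-1})$ and $t_j=c2^rs_{j-1}$, the second follows from (4.2) with $R=23c^24^r$.

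Let $M_j=L_{i''}/L_{i'}$, where $i'<i\le i''$ are the indices in block $j$. Its canonical factors are those of the block. The map $T_j$ fixes $\operatorname{span}M_j$ pointwise and preserves its orthogonal complement. Thus $M_j$ is a primitive sublattice of $T_jL$, and the quotient has rank $k(s_j)$ and determinant at least $(\varepsilon s_j/2)^{k(s_j)}$. Lemmas 4.2 and 4.1 yield
$$
\sum_j\Psi_{t_j}(T_jL)\ge\Bigl(1-\frac\varepsilon{93}\Bigr)\sum_j\mathcal E(M_j)-\frac\varepsilon{93}\sum_ik_i\sigma_i^2-\beta\sum_js_j^2k(s_j).
$$
By Lemma 1.5(b), $\sum_j\mathcal E(M_j)\ge\mathcal E(L)$. The third inequality now follows from (4.3) and (4.4).

**Step 4: encoding length.** After clearing denominators, we may assume that $L$ consists of integer vectors. Since the scales increase,
$$
1\le\det L_i\le(\det L)^{\operatorname{rank}(L_i)/n}\le\det L .
$$
Hence $1/\det L\le\sigma_i\le\det L$, which bounds the encoding lengths of $s_j$ and $\omega_{ij}$. By Minkowski's second theorem, $\operatorname{span}L_i$ is spanned by integer vectors of length at most $n^{n/2}\det L$. The projections $P_i$ are therefore rational and have polynomial encoding length. ∎

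## 5. Membership in AM and coAM

We now combine Theorems 3.3 and 4.3. Arthur does not have to verify the canonical filtration, because soundness uses only the first inequality in (4.1).

*Proof of Theorem 1.2.* Fix a rational $\varepsilon>0$ with $(1-4\varepsilon)\gamma>1+3\varepsilon$. Let $R$ be given by Theorem 4.3, and put $\eta=\varepsilon/R$. We first give a protocol for the NO-instances.

**Construction.** Merlin sends at most $n$ rational triples $(T_j,t_j,\theta_j)$ with $T_jL\ne\{0\}$ and $t_j>0$. Arthur checks that
$$
\sum_jT_j^{\mathsf T}T_j\preceq(1+\varepsilon)I,\qquad\sum_j\theta_j\ge(1+\varepsilon)\tau.\tag{5.1}
$$
Each $T_jL$ is a rational lattice, and a basis can be computed in polynomial time. The parties run the protocol of Theorem 3.3 in parallel on all pairs $(T_jL/t_j,\ \theta_j/t_j^2)$, with each error reduced to $1/(3n)$. Arthur accepts if every run accepts.

**Completeness.** Suppose that $\mathcal E(L)>\gamma\tau$. Merlin takes $T_j,t_j$ from Theorem 4.3 and chooses rationals $\theta_j$ of polynomial encoding length with
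$$
\eta n_jt_j^2\le\Psi_{t_j}(T_jL)-\theta_j\le2\eta n_jt_j^2 .
$$
Every pair satisfies the completeness hypothesis of Theorem 3.3. By (4.1), $\sum_j\theta_j\ge(1-4\varepsilon)\mathcal E(L)>(1+\varepsilon)\tau$. Thus Arthur accepts with probability at least $2/3$.

**Soundness.** Suppose that $\mathcal E(L)\le\tau$ and that (5.1) holds. Lemma 1.5(c) gives
$$
\sum_j\mathcal E(T_jL)\le(1+\varepsilon)\tau\le\sum_j\theta_j .
$$
Hence $\mathcal E(T_jL)\le\theta_j$ for some $j$, and that run accepts with probability at most $1/(3n)$. This proves membership in coAM.

**Membership in AM.** We use the random-point protocol of [GMR05, HLR09]. Arthur sends $\lceil27/\varepsilon^2\rceil$ independent uniform points of a fundamental parallelepiped. Merlin returns a lattice vector for each, and Arthur accepts if the mean squared distance is at most $(1+2\varepsilon)\tau$.

By Lemma 1.5(e), the squared distance of a uniform point to $L$ has variance at most $\mu(L)^2\mathcal E(L)\le3\mathcal E(L)^2$. The true sample mean therefore lies within $\varepsilon\mathcal E(L)$ of $\mathcal E(L)$ with probability at least $8/9$. Merlin can attain this mean and cannot go below it. This proves completeness and soundness, with a margin of $\varepsilon\tau$ that allows sampling to polynomial precision. ∎

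*Proof of Theorem 1.1.* By Lemma 1.5(e), $\mu(L)\le\tau$ implies $\mathcal E(L)\le\tau^2$, and $\mu(L)>\gamma\tau$ implies $\mathcal E(L)>(\gamma^2/3)\tau^2$. Thus $\gamma$-GapCRP reduces to $(\gamma^2/3)$-GapQE, and Theorem 1.2 applies. ∎

*Proof of Corollary 1.4.* By the preceding reduction, it suffices to treat $\gamma$-GapQE. As in [CN00], we must allow queries outside the promise. An oracle may answer NO when $\mathcal E(L)>\tau$ and YES when $\mathcal E(L)\le\gamma\tau$.

Fix a rational $\gamma_1\in(1,\gamma)$. If $\mathcal E(L)>\gamma_1\tau$, Theorem 1.2 with factor $\gamma_1$ lets Merlin prove that NO is allowed. Otherwise, the same theorem with threshold $\gamma_1\tau$ and factor $\gamma/\gamma_1$ lets him prove that YES is allowed.

Given a Turing reduction from SAT, Merlin can therefore send a consistent sequence of oracle answers and justify them in parallel. This gives $\mathrm{coNP}\subseteq\mathrm{AM}$, which collapses the polynomial hierarchy [BHZ87]. ∎

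## 6. Conclusion

We showed that the quantization error of a Euclidean lattice is strongly #P-hard to compute, although its approximation within any fixed factor above one is in $\mathrm{AM}\cap\mathrm{coAM}$. As a result, the covering radius problem is not NP-hard for any fixed factor above $\sqrt3$ unless the polynomial hierarchy collapses. The size of our trees grows rapidly with the accuracy, and the case of inverse-polynomial relative error remains open. So does the exact factor at which the covering radius problem ceases to be NP-hard.

## Appendix A. Sparsification

*Proof of Lemma 3.2.* Let $S$ be the set of vectors of $\Lambda$ of length at most $\rho$, and put $N=|S|$. If $N=1$, take $\Lambda'=\Lambda$. Otherwise $N\ge3$, and we choose a prime $q\in[4N,8N]$. Distinct points of $S$ are distinct modulo $q\Lambda$, since the segment joining them would otherwise contain $q+1$ points of $S$.

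Choose a uniformly random homomorphism $\varphi:\Lambda\to\mathbb Z/q\mathbb Z$. Call a point of $S$ *bad* if another point of $S$ has the same image. Each point is bad with probability less than $1/4$. By Markov's inequality and a union bound, there is a $\varphi$ for which the origin is not bad and at most $N/2$ points are bad.

Set $\Lambda'=\ker\varphi$, so that $\Lambda'\cap S=\{0\}$. We have $|\varphi(S)|\ge\max(2,N/2)$, and hence $|\varphi(S)|-1\ge N/4$. By the Cauchy–Davenport theorem, the $32$-fold sumset of $\varphi(S)$ has at least $\min(q,8N+1)=q$ elements. Every coset therefore contains a sum of $32$ vectors of $S$.

Finally, a packing argument gives $N\le(1+2\rho/\lambda_1)^n$, where $\lambda_1$ is the minimum distance of $\Lambda$. Thus $\log q$ is polynomially bounded, and so is the encoding length of the Hermite normal form basis of $\Lambda'$ relative to $\Lambda$. ∎

## Appendix B. The lower tail of the distance to a lattice

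We prove Lemma 4.1 from two results on log-concave measures. Below, $C_1,C_2,C_3$ are absolute constants.

* **The slicing theorem** [KL25, Theorem 1.2]. If the uniform measure on a convex body of volume one has covariance $gI$, then $g\le C_1$.
* **Guan's bound** [Gua24], in the integrated form used in [KL25, Section 2]. Let $X$ be a centered log-concave vector in $\mathbb R^k$ with identity covariance, and let $G$ be an independent standard Gaussian. For every $u>0$,
$$
m(u):=\mathbb E\operatorname{tr}\operatorname{Cov}(X\mid\sqrt uX+G)\ge k(1-C_2u).
$$

Letwin, Reis, and Rothvoss [LRR26] recently constructed strongly log-concave measures that are uniform modulo a lattice. We need only such a measure that is close to a Gaussian in relative entropy, and we construct it directly.

*Proof of Lemma 4.1.*

**Step 1: linear images of stable lattices.** This step adapts the extremal argument of [RS24, Section 6]. Let $g$ be the maximum of $\mathcal E(N)/\operatorname{rank}N$ over stable lattices of rank at most $\operatorname{rank}M$. It is attained by Mahler's compactness theorem.

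For such a lattice $N\subseteq\mathbb R^k$ of rank $k$, and for $Q\succ0$, put
$$
e(Q)=\mathcal E(Q^{1/2}N)=\mathbb E\min_{z\in N}(Y-z)^{\mathsf T}Q(Y-z),
$$
where $Y$ is uniform on $V(N)$. The minimizer is almost surely unique. By dominated convergence, $e$ is differentiable with gradient $\operatorname{Cov}X_Q$, where $X_Q$ is uniform on $Q^{-1/2}V(Q^{1/2}N)$. This set is a symmetric convex fundamental domain of $N$.

Let $a_1\ge\dots\ge a_k$ be the canonical scales of $Q^{1/2}N$, repeated according to rank, and let $b_1\ge\dots\ge b_k$ be the eigenvalues of $Q^{1/2}$. Every quotient of $N$ has determinant at most one. Thus every quotient of $Q^{1/2}N$ of rank $j$ has determinant at most $b_1\cdots b_j$. It follows that
$$
\sum_{i\le j}\log a_i\le\sum_{i\le j}\log b_i
$$
whenever $j$ is the rank of a quotient in the canonical filtration. Between these ranks the left side is linear in $j$ and the right side is concave, so the inequality holds for all $j$.

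Weak majorization and Lemma 1.5(b) now give
$$
e(Q)\le g\sum_ia_i^2\le g\sum_ib_i^2=g\operatorname{tr}Q.\tag{B.1}
$$
For a lattice attaining $g$, equality holds at $Q=I$. Comparing gradients shows that its Voronoi cell has covariance $gI$. Hence $g\le C_1$.

**Step 2: a nearly Gaussian uniform vector.** Return to an arbitrary $N$ as in Step 1. By (B.1), the function
$$
e(Q)+\log\det Q-(C_1+1)\operatorname{tr}Q
$$
is at most $\log\det Q-\operatorname{tr}Q$, so it attains its maximum on the positive definite cone. At a maximizer, $\operatorname{Cov}X_Q+Q^{-1}=(C_1+1)I$. Add to $X_Q$ an independent centered Gaussian of covariance $Q^{-1}$. The sum $X'$ is centered, log-concave, and uniform modulo $N$, with covariance $(C_1+1)I$.

Put $X=X'/\sqrt{C_1+1}$. The mutual information identity $I(X;\sqrt uX+G)=\frac12\int_0^um(v)\,dv$ of [GSV05] and Guan's bound give
$$
\mathrm{KL}(\sqrt uX+G\,\|\,\mathcal G_1)=\frac{ku}2-I(X;\sqrt uX+G)\le\frac{C_2ku^2}4 .
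$$
Take $u=(C_1+1)\sigma^2/T$. Then $\sigma X'+\sqrt TG$ is uniform modulo $\sigma N$ and has relative entropy at most $C_3k\sigma^4/T^2$ with respect to $\mathcal G_T$.

Choose these vectors independently for the canonical factors of $M$, and let $Y$ be their sum. By Lemma 1.5(b), $Y$ is uniform modulo $M$. The factors span orthogonal subspaces, so
$$
\kappa:=\mathrm{KL}(Y\,\|\,\mathcal G_T)\le\frac{C_3s^2}{T^2}\sum_ik_i\sigma_i^2.\tag{B.2}
$$

**Step 3: averaging Talagrand's inequality over translations.** Put $t=cs$, $T=\varepsilon t^2$, and $d=\operatorname{dist}(\cdot,M)$. The bounded periodic function
$$
f=\exp\bigl((\Psi_t(M)-d^2)/2t^2\bigr)
$$
has mean one on the torus. Let $q$ be the density of $Y$ with respect to $\mathcal G_T$. For each $y\in\operatorname{span}M$, the measure $d\nu_y(x)=f(x+y)q(x)\,d\mathcal G_T(x)$ is a probability measure, because $Y+y$ is uniform modulo $M$.

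Since $d$ is $1$-Lipschitz, (1.2) gives
$$
\|d(\cdot+y)\|_{L^2(\mathcal G_T)}\le\|d(\cdot+y)\|_{L^2(\nu_y)}+\sqrt{2T\,\mathrm{KL}(\nu_y\,\|\,\mathcal G_T)} .
$$
By the Cauchy–Schwarz inequality and the definition of $f$,
$$
\begin{aligned}
\int d(x+y)^2\,d\mathcal G_T(x)
&\le(1+\varepsilon)\Bigl(\int d(x+y)^2\,d\nu_y(x)+2t^2\,\mathrm{KL}(\nu_y\,\|\,\mathcal G_T)\Bigr)\\
&=(1+\varepsilon)\Bigl(\Psi_t(M)+2t^2\,\mathbb E\bigl[f(Y+y)\log q(Y)\bigr]\Bigr).
\end{aligned}
$$
Averaging over $y$ uniform on $V(M)$ yields $\mathcal E(M)\le(1+\varepsilon)(\Psi_t(M)+2t^2\kappa)$. By (B.2),
$$
\Psi_t(M)\ge(1-\varepsilon)\,\mathcal E(M)-\frac{2C_3}{\varepsilon^2c^2}\sum_ik_i\sigma_i^2 .
$$
Any integer $c\ge\sqrt{2C_3/\varepsilon^3}$ proves the lemma. ∎

## References

[Aut13] P. Autissier, *Un lemme matriciel effectif*, Math. Z. 273 (2013).

[BD98] M. Boué and P. Dupuis, *A variational representation for certain functionals of Brownian motion*, Ann. Probab. 26 (1998).

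[BG99] S. Bobkov and F. Götze, *Exponential integrability and transportation cost related to logarithmic Sobolev inequalities*, J. Funct. Anal. 163 (1999).

[BHZ87] R. Boppana, J. Håstad, and S. Zachos, *Does co-NP have short interactive proofs?*, Inform. Process. Lett. 25 (1987).

[BL26] H. Bennett and P. Ly, *Hardness of the binary covering radius problem in large $\ell_p$ norms*, arXiv:2603.03219.

[BM88] L. Babai and S. Moran, *Arthur–Merlin games: a randomized proof system, and a hierarchy of complexity classes*, J. Comput. System Sci. 36 (1988).

[Bor00] C. Borell, *Diffusion equations and geometric inequalities*, Potential Anal. 12 (2000).

[CN00] J.-Y. Cai and A. Nerurkar, *A note on the non-NP-hardness of approximate lattice problems under general Cook reductions*, Inform. Process. Lett. 76 (2000).

[CS99] J. H. Conway and N. J. A. Sloane, *Sphere Packings, Lattices and Groups*, 3rd ed., Springer, 1999.

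[Dad19] D. Dadush, *On approximating the covering radius and finding dense lattice subspaces*, STOC 2019.

[DK16] D. Dadush and G. Kun, *Lattice sparsification and the approximate closest vector problem*, Theory Comput. 12 (2016).

[DR16] D. Dadush and O. Regev, *Towards strong reverse Minkowski-type inequalities for lattices*, FOCS 2016.

[DSV09] M. Dutour Sikirić, A. Schürmann, and F. Vallentin, *Complexity and algorithms for computing Voronoi cells of lattices*, Math. Comp. 78 (2009).

[GMR05] V. Guruswami, D. Micciancio, and O. Regev, *The complexity of the covering radius problem*, Comput. Complexity 14 (2005).

[Gra84] D. Grayson, *Reduction theory using semistability*, Comment. Math. Helv. 59 (1984).

[GSV05] D. Guo, S. Shamai, and S. Verdú, *Mutual information and minimum mean-square error in Gaussian channels*, IEEE Trans. Inform. Theory 51 (2005).

[Gua24] Q. Guan, *A note on Bourgain's slicing problem*, arXiv:2412.09075.

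[HLR09] I. Haviv, V. Lyubashevsky, and O. Regev, *A note on the distribution of the distance from a lattice*, Discrete Comput. Geom. 41 (2009).

[KL25] B. Klartag and J. Lehec, *Affirmative resolution of Bourgain's slicing problem using Guan's bound*, Geom. Funct. Anal. 35 (2025); arXiv:2412.15044.

[KTK80] M. Kozlov, S. Tarasov, and L. Khachiyan, *The polynomial solvability of convex quadratic programming*, USSR Comput. Math. Math. Phys. 20 (1980).

[LRR26] B. Letwin, V. Reis, and T. Rothvoss, *Strongly log-concave measures and lattices*, arXiv:2610.29238.

[LXX26] L. Li, Y. Xia, and Z. Xu, *Maximin dispersion over simple polyhedral domains: strong NP-completeness and exact algorithms*, arXiv preprint, 2026.

[Mag17] A. Magazinov, *A proof of a conjecture by Haviv, Lyubashevsky and Regev on the second moment of a lattice Voronoi cell*, arXiv:1707.03809.

[ORW22] O. Ordentlich, O. Regev, and B. Weiss, *New bounds on the density of lattice coverings*, J. Amer. Math. Soc. 35 (2022).

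[RS24] O. Regev and N. Stephens-Davidowitz, *A reverse Minkowski theorem*, Ann. of Math. 199 (2024).

[Sha03] A. Shapiro, *Inference of statistical bounds for multistage stochastic programming problems*, Math. Methods Oper. Res. 58 (2003).

[SW14] U. Shapira and B. Weiss, *A volume estimate for the set of stable lattices*, C. R. Math. 352 (2014).

[Tal96] M. Talagrand, *Transportation cost for Gaussian and other product measures*, Geom. Funct. Anal. 6 (1996).

[Val79] L. Valiant, *The complexity of computing the permanent*, Theoret. Comput. Sci. 8 (1979).

[Val26] F. Vallentin, *The complexity of computing the covering radius of a Euclidean lattice*, arXiv:2609.35027.
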